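\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\IN}{{\mathbb N}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IK}{{\mathbb K}}
\newcommand{\IT}{{\mathbb T}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\al}{{\alpha}}
\newcommand{\be}{{\beta}}
\newcommand{\ga}{{\gamma}}
\newcommand{\de}{{\delta}}
\newcommand{\ep}{{\varepsilon}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
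\newcommand{\La}{{\Lambda}}
\newcommand{\om}{{\omega}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\s}{{\sigma}}
\newcommand{\p}{{\partial}}
\newcommand{\ts}{{\tilde s}}
\newcommand{\tPhi}{{\widetilde\Phi}}

\begin{document}
\title{Global monomialization of a quasianalytic morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A proper mapping in any real quasianalytic class can be made monomial by global blowings-up and global power substitutions of its source and target. The monomials can be taken squarefree and pairwise coprime. Belotto da Silva and Bierstone obtained monomial form by a family of local modifications, and showed that global blowings-up alone do not suffice. Our proof also applies, in class $\cC^p$ for any finite $p$, to all mappings definable in a polynomially bounded $o$-minimal structure. It gives a strong factorization theorem for definable bijections.
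\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This article concerns resolution of singularities of a mapping by global operations on its source and target. Belotto da Silva and Bierstone \cite[Thm.\,1.5]{BB} proved that a proper mapping in a real quasianalytic class becomes monomial after \emph{local} blowings-up and power substitutions. The outcome is a countable family of diagrams with overlapping images, in which different parts of one fibre may call for different modifications of the target. They also showed that global blowings-up cannot achieve monomial form, already for real-analytic mappings \cite[Thm.\,1.7]{BB}.

We show that the obstruction disappears when the power substitutions are made global too. One diagram then suffices, every centre is a closed submanifold, and both modifications are proper. We also improve the normal form from monomial to semistable. The proof does not use the local monomialization theorem.

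Local monomialization of algebraic and analytic morphisms is due to Cutkosky \cite{C1,C3}. Global smooth blowings-up are known to monomialize dominant morphisms of threefolds \cite{C2} and locally toroidal morphisms \cite{Ah}. Semistable reduction of algebraic morphisms \cite{AK,ALT,ATW} holds in every dimension, but the new source is not obtained from the given one by smooth blowings-up. These global results are algebraic. Rolin and Servi \cite{RS} monomialize definable functions, locally, in generalized quasianalytic classes. Bierstone and Parusi\'nski \cite{BP} give a global smoothing of a subanalytic set.

\medskip
Let $\cQ$ be a real quasianalytic class (see \S\ref{subsec:cases}), and let $\Phi:M\to N$ be a morphism of $\cQ$-manifolds. Manifolds are Hausdorff, second countable and of pure dimension. Let $D\subset M$ and $E\subset N$ be simple normal crossings (SNC) divisors, possibly empty.

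\begin{definition}\label{def:ss}\emph{Semistable morphism.}
We call $\Phi$ \emph{semistable} if, for every $a\in M$, there are coordinates $(u,v)=(u_1,\dots,u_r,v_1,\dots,v_s)$ centred at $a$ and $(x,y,z)$ centred at $\Phi(a)$ in which $\Phi$ is given by
\begin{equation}\label{eq:ss}
x_j=\prod_{i\in I_j}u_i\quad(j=1,\dots,e),\qquad
y_l=v_l\quad(l=1,\dots,s'),\qquad z=0.
\end{equation}
Here $I_1,\dots,I_e$ are nonempty and pairwise disjoint, $s'\le s$, and $D=\{u_1\cdots u_r=0\}$. The divisor $E$ consists of all hyperplanes $\{x_j=0\}$ and perhaps some of the hyperplanes $\{z_l=0\}$. We call $\Phi$ \emph{transverse} if none of the latter occur in $E$, and \emph{dominant} if there are no variables $z$.
\end{definition}

A transverse semistable morphism is monomial in the sense of \cite[Def.\,1.3]{BB}.

\begin{definition}\label{def:global}\emph{Global power substitution.}
Let $H\subset M$ be a closed smooth hypersurface, with local equation $u=0$ in charts $(u,v)$, and let $k$ be a positive integer. The \emph{power substitution} $M'\to M$ \emph{of exponent $k$ along $H$} is defined as follows. If $k$ is odd, $M'$ is $M$ with the charts $(\tilde u,v)$, $u=\tilde u^k$. If $k$ is even, we cut $M$ along $H$, glue two copies of the result along their boundary, and use the charts $(\tilde u,v)$, $u=\pm\tilde u^k$.

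Roots of positive $\cQ$-functions are of class $\cQ$, so $M'$ is a $\cQ$-manifold without boundary. Over a chart, $M'\to M$ is exactly the power substitution of \cite[Def.\,1.9]{BB}.

A power substitution, or a blowing-up with closed smooth centre, is \emph{compatible} with $D$ if $H$, or the centre, has simple normal crossings with $D$. The new divisor is the inverse image of the union of $D$ with $H$, or with the centre. Each operation may be performed on an open and closed subset, leaving the rest unchanged. A sequence of operations is \emph{locally finite} if only finitely many are nontrivial over any compact set.
\end{definition}

\begin{theorem}[Global monomialization of a real quasianalytic morphism]\label{thm:main}
Suppose that $\Phi$ is proper and that $\Phi^{-1}(E)$ is nowhere dense. Then there is a commutative diagram of $\cQ$-morphisms
\[
\begin{tikzcd}
(\widetilde M,\widetilde D)\arrow{d}{\tPhi}\arrow{r}{\s}&(M,D)\arrow{d}{\Phi}\\
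(\widetilde N,\widetilde E)\arrow{r}{\tau}&(N,E)
\end{tikzcd}
\]
in which
\begin{enumerate}
\item $\s$ and $\tau$ are composites of locally finite sequences of compatible global blowings-up and global power substitutions; in particular, they are proper and surjective;
\item $\tPhi$ is semistable;
\item if $\Phi$ has the same generic rank on all components of $M$ (for example, if $M$ is connected), then $\tPhi$ is transverse.
\end{enumerate}
\end{theorem}

The condition on $\Phi^{-1}(E)$ holds for every morphism of pairs in the sense of \cite{BB}. Applying Theorem \ref{thm:main} to the components of $M$ and restricting to charts, we recover \cite[Thm.\,1.5]{BB}.

\subsection{Definable mappings}
The proof takes place on manifolds with corners. There, a \emph{modification} is a finite composite of cuts along closed hypersurfaces, blowings-up of corners and power substitutions along faces (Definition \ref{def:mod}). It is bijective over a dense open set. Semistability is defined by \eqref{eq:ss}, with the boundaries as divisors. In this form the theorem needs neither quasianalyticity nor continuity of the mapping.

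\begin{theorem}[Monomialization of a definable mapping]\label{thm:def}
Let $f:(0,1)^m\to(0,1)^n$ be definable in a polynomially bounded $o$-minimal expansion of the real field, and let $p$ be a positive integer. Then there are definable $\cC^p$ modifications $\s:X\to[0,1]^m$, $\tau:Y\to[0,1]^n$ and a semistable mapping $\tilde f:X\to Y$ such that $\tau\circ\tilde f=f\circ\s$ on a dense open set. In the structure generated by a quasianalytic class $\cQ$, the same holds with $\cQ$ in place of $\cC^p$.
\end{theorem}

\begin{corollary}[Strong factorization]\label{cor:fact}
\textup{(1)} In Theorem \ref{thm:main}, if $\dim M=\dim N$ and $\Phi$ is generically of maximal rank, then $\tPhi$ is a local isomorphism.

\textup{(2)} In Theorem \ref{thm:def}, if $f$ induces a bijection of dense open sets, then $\tilde f$ is an isomorphism. Thus $f$ is generically the inverse of a modification followed by a modification.
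\end{corollary}

\begin{remarks}\label{rem:sharp}
(1) Properness cannot be omitted. The critical values of $(\sin x)/x$ accumulate at $0$, and all would have to lie in the locally finite set $\tau(\widetilde E)$.

\smallskip\noindent
(2) Theorem \ref{thm:def} characterizes polynomial boundedness. Every other $o$-minimal expansion of the real field defines $e^{-1/x}$ \cite{Mi}, and this function is not comparable to a power of $x$. We cannot take $p=\infty$, since a definable function of one variable need not be piecewise $\cC^\infty$ \cite{LR}.

\smallskip\noindent
(3) The construction is not canonical, and it does not avoid the locus where $\Phi$ is already monomial. We make no claim about complex or algebraic morphisms.
\end{remarks}

\begin{remark}\label{rem:idea}\emph{Plan of the proofs.}
Let $\IT=(0,\infty)$. We cut the source and target into compactifications of copies of $\IT^m$ and $\IT^n$. The main steps are the following.

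\smallskip\noindent
I. Definable functions become monomial on the cells of a cylindrical decomposition (Section \ref{sec:fun}). This use of a preparation theorem follows \cite{Pa,RS}. The $\cC^p$ estimates adapt the Yomdin--Gromov method, as presented in \cite{PW}.

\smallskip\noindent
II. A definable mapping becomes a coordinate projection on cells (Section \ref{sec:straight}). As in \cite{BB}, we treat one component at a time. The new difficulty is that each cut creates a face on which the mapping must be monomial too. Everything reduces to relative dimension two. There we use a diagonal flow, along which the required cuts are level sets of the component itself.

\smallskip\noindent
III. A coordinate projection is made semistable on the compactifications (Section \ref{sec:toric}). We use slabs like those of the birational cobordisms of Morelli and W{\l}odarczyk (see \cite{W}), and a theorem of Adiprasito and Pak \cite{AP}.

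\smallskip\noindent
IV. The corners are removed by reflection, in the manner of Davis and Januszkiewicz \cite{DJ} (Section \ref{sec:proof}).
\end{remark}

\section{Manifolds with corners}\label{sec:corners}

\subsection{The two classes of functions}\label{subsec:cases}
A \emph{real quasianalytic class} $\cQ$ consists of sheaves of algebras of $\cC^\infty$ functions which contain the polynomials, are closed under composition, local inverses and division by a coordinate, and contain no nonzero flat germ \cite[Def.\,3.1]{BB}. We treat two cases together.

\begin{itemize}
\item[(Q)] \emph{Regular} means of class $\cQ$. \emph{Definable} refers to the expansion $\IR_\cQ$ of the real field by restrictions of $\cQ$-functions to compact cubes. We put $\IK=\IQ$ and $\La=\IN$.
\item[(P)] \emph{Definable} refers to a polynomially bounded $o$-minimal structure with field of exponents $\IK$. \emph{Regular} means $\cC^p$ and locally definable. We put $\La=\IN\cup\{\la\in\IK:\la\ge p\}$.
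\end{itemize}

In case (P), all notions below depend on $p$, and we say \emph{of class $p$} when this matters. Class $p+1$ implies class $p$. Every assertion is made for all $p\ge1$. In case (Q), mention of the class is to be ignored.

A function on an orthant is regular if it locally has a regular extension. In case (P), by the finite reflection formula of Hestenes, it is enough that the function be definable and $\cC^p$ in the interior, with derivatives of order $\le p$ extending continuously. The function $u^\la$ is regular on $[0,\infty)$ for $\la\in\La$. Finitely many positive elements of $\IK$ can be moved into $\La$ by multiplication by one positive integer.

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$. We freely use cell decomposition and definable choice \cite{vdD}. A nonzero definable germ of one variable, at $0^+$ or $\infty$, is asymptotic to $ct^\la$ with $\la\in\IK$ \cite{Mi}. We need two further results.

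\begin{theorem}[{\cite{RSW}, \cite[Sect.\,4]{RS}, \cite{No}}]\label{thm:terms}
The structure $\IR_\cQ$ is $o$-minimal and polynomially bounded, with field of exponents $\IQ$. Each definable function is given piecewise by finitely many terms. These are built from variables and constants by sums, products, reciprocals, roots and restricted $\cQ$-functions, each extended by $0$ outside its domain.
\end{theorem}

\begin{theorem}[Preparation theorem \cite{DS}]\label{thm:prep}
Let $f(x,s)$ be definable on $\IR^n\times\IR$. Then $\IR^{n+1}$ is a finite union of definable sets, on each of which
\[
f=a(x)\,|s-\theta(x)|^\la\,U(x,s),\qquad 1/2<U<2,\qquad s\ne\theta(x),
\]
with $a,\theta,U$ definable and $\la\in\IK$.
\end{theorem}

\subsection{Models and modifications}
A \emph{unit} is a positive regular function. A \emph{model} is a manifold with corners $X$, with charts $(u,v)\in[0,\infty)^r\times\IR^s$, subject to two conditions. First, the transition mappings are regular, and near any point they carry each vanishing boundary coordinate $u_i$ to a boundary coordinate times a unit. Secondly, each germ $\{u_i=0\}$ is the germ of a \emph{face}, that is, of a closed connected set which is locally a single boundary hyperplane.

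A \emph{corner} is a connected component of $X$ or of an intersection of faces. It is again a model. A function on the interior $X^\circ$ is \emph{monomial on} $X$ if, near each point of $X$, it equals $u^\al$ times a unit, with $\al\in\IK^r$. We call $\al_i$ its \emph{order} along the face $\{u_i=0\}$.

The vector fields $u_i\p_{u_i}$ and $\p_{v_j}$ form local bases of the \emph{log tangent bundle}. If $h$ is monomial, then $d\log h$ is a continuous section of the dual bundle. A regular mapping which pulls back boundary coordinates to monomials induces a mapping of log tangent bundles, its \emph{log differential}.

\begin{definition}\label{def:mod}\emph{Modifications.}
A \emph{modification} is a finite composite of the following operations, each performed on an open and closed subset.
\begin{enumerate}
\item \emph{Cut.} Let $g$ be a continuous function which is one of the coordinates $v_j$ of a chart near each of its zeros. Replace $X$ by $\{g\ge0\}\sqcup\{g\le0\}$, with new boundary coordinate $\pm g$.
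\item \emph{Blowing-up} of a corner $\{u_1=\dots=u_c=0\}$. Its charts are given, for $j\le c$, by $u_j=u_j'$ and $u_i=u_j'u_i'$ for $i\le c$, $i\ne j$, with all $u_i'\ge0$.
\item \emph{Power substitution} $u_1=(u_1')^\la$ along a face, where $0\ne\la\in\La$.
\end{enumerate}
A modification without cuts is called \emph{combinatorial}.
\end{definition}

The transition mappings lift because boundary coordinates are determined up to units. So each operation yields a model. The log differential of a combinatorial modification is an isomorphism.

\begin{lemma}[Criterion for semistability; cf.\ {\cite[Thm.\,4.4]{BB}}]\label{lem:crit}
A regular mapping $f:X\to Y$ is dominant semistable if and only if, at each $a\in X$, the boundary coordinates vanishing at $f(a)$ pull back to units times products of disjoint sets of boundary coordinates, and the log differential is surjective. In particular, a composite of dominant semistable mappings is dominant semistable.
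\end{lemma}

\begin{proof}
Necessity is clear. Conversely, absorb each unit into one factor of its product. If $y_l$ are the remaining target coordinates, then $u_i\p_{u_i}y_l$ vanishes at $a$. So surjectivity implies that $\p y/\p v$ has independent rows, and the $y_l$ can be taken among the coordinates $v$.
\end{proof}

\begin{lemma}[Lifting a modification of the target]\label{lem:lift}
Let $X,Y$ be compact models, and let $f:X\to F$ be a dominant semistable mapping to a corner $F$ of $Y$. Given a modification $Y'\to Y$, there are a modification $X'\to X$ and a lifting $X'\to Y'$ of $f$ which, on each component, is a dominant semistable mapping to a corner of dimension $\dim F$.
\end{lemma}

\begin{proof}
Each operation on $Y$ restricts to a modification $F'\to F$, where $F'$ is a union of corners. For a cut or power substitution, take the inverse image of $F$. For a blowing-up whose centre does not contain $F$, take the strict transform. If the centre contains $F$ and is cut out by faces $G_1,\dots,G_c$, intersect the inverse image of $F$ with the strict transforms of $G_2,\dots,G_c$; this gives a copy of $F$. So it suffices to treat one operation with $F=Y$.

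A cut by $g$ lifts to the cut by $g\circ f$. A power substitution along $G$ lifts to those of the same exponent along all faces in $f^{-1}(G)$.

Consider the blowing-up of a corner $C$, cut out by faces $G_j=\{x_j=0\}$, $j\le c$. For every choice of faces $H_j\subset f^{-1}(G_j)$, in any order, blow up the part over $C$ of the intersection of the strict transforms of $H_1,\dots,H_c$. Along each new face, $x_1,\dots,x_c$ have order $1$, and the other boundary coordinates of $Y$ have order $0$. At a point over $C$ we therefore have $x_j=m_0m_j\cdot\text{unit}$. Here $m_0$ is the product of the new boundary coordinates, and $m_j$ is the product of the old ones lying over $G_j$. By construction some $m_j$, $j\ge1$, is an empty product; say $m_1=1$. Then $f$ lifts to the chart $(x_1,x_2/x_1,\dots,x_c/x_1)$, and Lemma \ref{lem:crit} applies.
\end{proof}

\section{Toric models and dissections}\label{sec:tori}

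In this section, we replace modifications by operations on $\IT^n$ that do not refer to a particular compactification.

\subsection{Toric models}
A \emph{fan} will be a complete simplicial fan $\Si$ in $\IR^n$, with a generator in $\IK^n$ chosen on each ray. Complete the generators $b_1,\dots,b_r$ of a cone $\ka\in\Si$ to a basis $b_1,\dots,b_n$ of $\IK^n$. The formula $\log t=\sum(\log u_i)b_i$ identifies $\IT^n$ with the interior of $X_\ka=[0,\infty)^r\times\IT^{n-r}$. Put $O_\ka=\{0\}\times\IT^{n-r}$. The charts $X_\ka$ glue to a compact model $X_\Si$, a \emph{toric model} of $\IT^n$. For $\IK=\IQ$ it is the nonnegative part of a toric variety.

The cubes $[0,1]^n$ in the charts of the maximal cones cover $X_\Si$. The vector fields $t_i\p_{t_i}$ form a basis of the log tangent bundle, and $t^\ga$ has order $\langle\ga,b\rangle$ along the face with generator $b$.

A power substitution multiplies a generator by $\la$. A blowing-up is the star subdivision at the sum of the generators of a cone. So every star subdivision along a ray of $\IK^n$ is realized by a combinatorial modification. Given a linear form with coefficients in $\IK$, we can arrange in this way that it changes sign on no cone. Indeed, subdividing a $2$-dimensional cone at the ray where the form changes sign reduces the number of such $2$-dimensional cones.

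\begin{lemma}[Extension of a monomial mapping]\label{lem:ext}
Let $m_1,\dots,m_k$ be monomial on $X_\Si$, and let $T$ be a fan in $\IR^k$. After a combinatorial modification of $X_\Si$, the mapping $(m_1,\dots,m_k)$ extends to a regular mapping to $X_T$ which pulls back monomial functions to monomial functions.
\end{lemma}

\begin{proof}
On the chart of a maximal cone $\ka$, we have $m_j=t^{\ga_j}\cdot\text{unit}$. Let $\Gamma_\ka:\IR^n\to\IR^k$ have components $\ga_j$. Subdivide so that no form $\ell\circ\Gamma_\ka$ changes sign on a cone, where $\ell$ runs over equations of the walls of $T$. Then $\Gamma_\ka$ maps each new cone in $\ka$ into a maximal cone of $T$. The coordinates of the chart of the latter pull back to functions $u^\al\cdot\text{unit}$ with $\al\ge0$. After power substitutions, $\al\in\La^n$.
\end{proof}

\begin{definition}\label{def:tame}
A function on $\IT^n$ is \emph{tame} (respectively, \emph{monomial}) if it is regular (respectively, monomial) on some toric model. It is \emph{normal} if it is zero or, up to sign, monomial. A \emph{monomial mapping} $\IT^n\to\IT^k$ is one whose components are monomial.
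\end{definition}

\begin{lemma}[Properties of monomial functions]\label{lem:mon}\hfill
\begin{enumerate}
\item Tame and monomial functions remain so after pull-back by a monomial mapping. Finitely many of them are regular, respectively monomial, on a combinatorial modification of any given toric model.
\item Sums, products and $\IK$-powers of monomial functions are monomial. A bounded monomial function is tame. A sum of two normal functions is a monomial function times a tame function.
\item If $m$ is monomial of class $p$, then $|(t\p_t)^\al m|\lesssim m$ for $|\al|\le p$. In particular, $m$ changes by a bounded factor when the $t_i$ do.
\item In case \textup{(Q)}, let $h$ be a monomial function times a tame function. If $h\asymp m$ with $m$ monomial, then $h$ is monomial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from Lemma \ref{lem:ext}, applied also to the identity.

(2) The function $1+t$ is monomial on $\IT$, and $m_1+m_2=m_1(1+m_2/m_1)$. A bounded monomial function has nonnegative orders, which lie in $\La$ after power substitutions. In particular, $m_i/(m_1+m_2)$ is tame, which gives the last assertion.

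(3) In a chart, the $t_i\p_{t_i}$ are constant linear combinations of the $u_i\p_{u_i}$.

(4) We can assume that $h$ is regular and $m=u^\al$ near a given point. By the division and quasianalyticity axioms, $h=u^\be h_1$, where $h_1$ is regular and vanishes identically on no germ $\{u_i=0\}$. Then $h_1\asymp u^{\al-\be}$ forces $\al=\be$, so $h_1$ is a unit.
\end{proof}

\subsection{Frames}
A \emph{frame} of an $n$-dimensional model is an $n$-tuple $t$ of monomial functions such that $d\log t_1,\dots,d\log t_n$ are everywhere a basis of the log cotangent bundle.

\begin{lemma}[A framed model is toric]\label{lem:frame}
A frame $t$ of a compact connected model $X$ extends to an isomorphism of $X$ with a toric model.
\end{lemma}

\begin{proof}
For a face $H$, let $b_H\in\IK^n$ be the vector of orders of $t$ along $H$. Let $S$ be a stratum, that is, a connected component of the set of points lying on exactly $r$ faces. The vectors $b_H$, $H\supset S$, are the values of $d\log t$ on the $u_i\p_{u_i}$ at a point of $S$. So they are independent, and generate a simplicial cone $\ka(S)$.

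Near $S$, the first $r$ coordinates of $X_{\ka(S)}$ pull back to the boundary coordinates times units, and the others pull back to units. By the inverse function theorem, $t$ extends to a local isomorphism from a neighbourhood of $S$ to $X_{\ka(S)}$.

The induced mapping $S\to O_{\ka(S)}\cong\IT^{n-r}$ is proper. Indeed, a point of $\overline S\setminus S$ lies on a further face, so some $t^\ga$ with $\ga\perp\ka(S)$ tends to $0$ there. This mapping is thus a covering of a simply connected space, and so a bijection. In particular, $t:X^\circ\to\IT^n$ is bijective.

If $b$ lies in the relative interior of $\ka(S)$, it follows that $t^{-1}(\ep^b)$ tends to a point of $S$ as $\ep\to0$. So the relative interiors of the cones of distinct strata are disjoint. The faces of $\ka(S)$ are the cones of the neighbouring strata. Hence the cones form a fan $\Si$, and $t$ extends to a bijective local isomorphism $X\to X_\Si$. The fan is complete because $X$ is compact.
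\end{proof}

A \emph{frame of} $\IT^n$ is a monomial mapping $\psi:\IT^n\to\IT^n$ such that
\[
|\det(\p\log\psi_i/\p\log t_j)|\gtrsim1.
\]
It is a frame of every toric model on which its components are monomial. By Lemma \ref{lem:frame}, $\psi$ is bijective and $\psi^{-1}$ is a frame.

\begin{definition}\label{def:diss}\emph{Dissections.}
A \emph{dissection} of $\IT^n$ is a finite family of mappings $\IT^n\to\IT^n$, called \emph{cells}, obtained from the identity by repeating two moves:
\begin{enumerate}
\item replace a cell $\phi$ by $\phi\circ\psi$, where $\psi$ is a frame;
\item replace a cell by the two cells given by the substitutions $t_i\mapsto(1+t_i)^{\pm1}$ in one coordinate.
\end{enumerate}
Cells are monomial open embeddings, whose images are disjoint and have dense union. We regard a cell as its image together with coordinates.
\end{definition}

\begin{lemma}[Realization of a dissection]\label{lem:real}
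Given a dissection and a toric model $X$ of $\IT^n$, there is a modification of $X$ whose components are toric models of the cells.
\end{lemma}

\begin{proof}
For move (1), make the components of $\psi^{-1}$ monomial by a combinatorial modification, and apply Lemma \ref{lem:frame}. For move (2), use Lemma \ref{lem:ext} to make $g=(t_i-1)/(t_i+1)$ regular. Since $d\log t_i$ vanishes nowhere, $g$ defines a cut. On the side where $t_i^{\pm1}\ge1$, replace $t_i$ by the monomial function $t_i^{\pm1}-1$. This multiplies $\bigwedge d\log t_j$ by $1/g$ times a nowhere vanishing regular function. So we get a frame of that side, and Lemma \ref{lem:frame} applies again.
\end{proof}

\section{Cylindrical monomialization of functions}\label{sec:fun}

Write $(x,y)$ for a point of $\IT^n\times\IT^d$, and call $\IT^n$ the \emph{base}. A dissection is \emph{vertical} if none of its moves changes $x$. It is \emph{over} $\IT^n$ if it is obtained by dissecting the base, taking the product with $\IT^d$, and then dissecting each cell vertically. A dissection of $\IT^{n+1}$ is \emph{cylindrical} if it is over $\IT^n$ with a cylindrical dissection of the base (there is no condition on $\IT^0$). It is then over $\IT^k$ for every $k\le n$.

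\begin{proposition}\label{prop:fun}
Finitely many definable functions on $\IT^n$ are normal on the cells of some cylindrical dissection.
\end{proposition}

This is trivial for $n=0$. Throughout this section we assume it for $\IT^n$, in every class, and prove it for $\IT^{n+1}$. The intermediate results are then valid for all $n$.

\subsection{Refining the base}\label{subsec:base}
An assertion about $\IT^n\times\IT^d$ holds \emph{after refining the base} if it holds over each cell of some dissection of $\IT^n$. The pull-back of a vertical dissection by a monomial mapping of the base is again a vertical dissection. All assertions to which we apply the phrase are preserved by such pull-backs.

Given finitely many dissections of $\IT^n$, apply Proposition \ref{prop:fun} to the coordinates of all their cells, extended by $0$. Each cell of the resulting cylindrical dissection maps, by a monomial mapping, into a cell of each given dissection. Therefore \emph{finitely many refinements of the base, simultaneous or successive, can be replaced by one cylindrical refinement}. We will use this without further mention.

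After refining the base, finitely many definable functions of $x$ are normal and totally ordered. Using characteristic functions, we can also assume that the base lies in an open cell of a given cell decomposition.

Let $\al<\be\le\infty$ be definable functions of $x$. We identify the \emph{band} $\{\al(x)<s<\be(x)\}$ with $\IT^n\times\IT$ by its \emph{standard coordinate} $\ts=(s-\al)/(\be-s)$, or $\ts=s-\al$ if $\be=\infty$. For finite $\be$,
\[
s=[\al,\be](\ts):=\frac{\al+\be\ts}{1+\ts}.
\]
Let $\Delta$ denote the distance from $s$ to the nearest end of the band. The following hold after refining the base.
\begin{enumerate}
\item[(B1)] The bands between definable functions $0=\theta_0<\dots<\theta_l=\infty$ form a vertical dissection. Indeed, apply move (2) to $s/\theta_1$, pass to standard coordinates by rescaling and inversion, and repeat on the upper band.
\item[(B2)] If $\theta\le\al$ or $\theta\ge\be$, then $|s-\theta|$ is monomial on the band. It equals $(|\al-\theta|+|\be-\theta|\ts)/(1+\ts)$, or $\al-\theta+\ts$.
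\item[(B3)] We have $\ts\p_\ts=\varrho\,\p_s$, where $\varrho=(s-\al)(\be-s)/(\be-\al)$, or $\varrho=s-\al$. The function $\varrho$ is monomial, and $\Delta/2\le\varrho\le\Delta$.
\end{enumerate}
A band of a band is a band. Its two standard coordinates differ by a factor depending only on $x$, and so by a vertical frame.

\subsection{Functions of one variable over the base}

\begin{lemma}[Regularity from estimates along the fibres]\label{lem:reg}
In case \textup{(P)}, put $q=p+1$. Let $h(x,s)$ be a definable $\cC^q$ function on $\IT^n\times\IT$ such that $h_k=(s\p_s)^kh$ is bounded for $0\le k\le q$. After refining the base, $h$ is tame of class $p$.
\end{lemma}

\begin{proof}
All refinements will be of class $q$.

\smallskip\noindent
\emph{Step 1: a new variable.}
Apply Theorem \ref{thm:prep} to $h_1,\dots,h_q$, and decompose into bands contained in the resulting sets. Choose monomial functions $\theta_1<\dots<\theta_l$ of $x$ which include $1$, the finite nonzero ends of the bands, and all nonzero $|\theta|$ from the preparation. Put
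\[
\de(x,s)=\max_j\,\min(s/\theta_j,\ \theta_j/s).
\]
Fix $(x,s)$ with $\de<1/2$, and $k\ge1$. On the interval $(2\de s,s/(2\de))$, the function $h_k(x,\cdot)$ has constant sign and is uniformly comparable to a multiple of a power of the variable. So $|h_k|\gtrsim|h_k(x,s)|$ on the part of this interval to the left of $s$, or on the part to the right. Integration gives
\[
|h_k(x,s)|\log(1/(2\de))\lesssim\sup|h_{k-1}|.
\]
Hence the definable function $\ep\mapsto\sup\{|h_k|:\de\le\ep\}$ tends to $0$ with $\ep$. By polynomial boundedness, there is a rational $\eta>0$ with $|h_k|\lesssim\de^{q\eta}$ for $1\le k\le q$.

The function $w=\sum_j s^\eta/(s^\eta+\theta_j^\eta)$ is tame, and maps each fibre diffeomorphically onto $(0,l)$. We have $w_1:=s\p_sw\asymp\de^\eta$ and $|(s\p_s)^kw_1|\lesssim w_1$. Write $h=H(x,w)$. Since $\p_w=w_1^{-1}s\p_s$, the derivative $\p_w^kH$ is $w_1^{-k}$ times a combination of $h_1,\dots,h_k$ with bounded coefficients. So $\p_w^kH$ is bounded for $k\le q$.

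\smallskip\noindent
\emph{Step 2: derivatives along the base.}
Consider the following condition.
\begin{itemize}
\item[$(*_i)$] Near each point of some toric model $Z$ of the base, in local coordinates $u$, the derivatives $\p_u^\al\p_w^kH$ with $|\al|\le i$ and $|\al|+k\le q$ are bounded, uniformly in $w$.
\end{itemize}
It is preserved by monomial base change, and $(*_0)$ holds. Assume $(*_{i-1})$, where $i\le q$, and work over one of the cubes covering $Z$. Let $V(u,w)$ be the vector of all $\p_u^\al\p_w^kH$ with $|\al|=i$ and $i+k\le q$.

For $u$ outside a nowhere dense definable set, $V(u,\cdot)$ is bounded. Indeed, each entry is a derivative $\p G/\p u_a$ of a bounded definable $\cC^1$ function $G$. If the claim failed, such a derivative would tend to infinity at one end of $(0,l)$ for all $u$ in a box. After shrinking the box, it would have constant sign for $w$ near that end. Integration in $u_a$ and Fatou's lemma would contradict the boundedness of $G$.

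For these $u$, choose definably $\ga_j(u)\in(0,l)$ so that the $V(u,\ga_j(u))$ form a basis of the span of all $V(u,w)$, whose volume is at least half the supremum over such bases. By Cramer's rule,
\begin{equation}\label{eq:cramer}
V(u,w)=\sum_jc_jV(u,\ga_j(u)),\qquad|c_j|\le2.
\end{equation}
Refine the base so that each new cell lies in one cube, the number of $\ga_j$ is constant, and the bounded functions $\ga_j$ and $G_{jk}=(\p_w^kH)(u,\ga_j(u))$, $k\le q-i$, are tame. Take a toric model of the new cell on which these functions are regular and which maps regularly to $Z$. Let $u'$ be local coordinates on it, and put $H'(u',w)=H(u(u'),w)$.

Let $|\al|=i$ and $k\le q-i$. The chain rule and $(*_{i-1})$ give
\[
\p_{u'}^\al\p_w^kH'(u',w)=L(V(u,w))+O(1),\qquad
\p_{u'}^\al G_{jk}=(\p_{u'}^\al\p_w^kH')(u',\ga_j)+O(1),
\]
where the linear form $L$ depends on $\al,k,u'$ but not on $w$. So $L(V(u,\ga_j))$ is bounded. By \eqref{eq:cramer}, so is $L(V(u,w))$. This proves $(*_i)$.

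\smallskip\noindent
\emph{Step 3.}
Assume $(*_q)$. Take a toric model of $\IT^{n+1}$ which maps regularly to $Z$ and on which $w$ is regular. Near any of its points, the derivatives of $H$ of order $\le p$, composed with $(u,w)$, have bounded gradient. So they extend continuously to the boundary. By the chain rule, so do the derivatives of $h$ of order $\le p$.
\end{proof}

\begin{lemma}[Monomialization on bands]\label{lem:bands}
Given finitely many definable functions $f$ on $\IT^n\times\IT$, there is, after refining the base, a decomposition into bands on each of which all $f$ and $\ts\p_\ts f$ are normal.
\end{lemma}

\begin{proof}
A normal function stays normal on a smaller band. So it is enough to make one function $f$ normal; the assertion on $\ts\p_\ts f$ then follows by treating $s\p_sf$ and using (B3). By Theorem \ref{thm:prep} and (B2), any definable function satisfies the following on suitable bands:
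\begin{equation}\label{eq:prep}
\text{$f=0$, or $f$ has constant sign and $|f|\asymp m:=a(x)|s-\theta(x)|^\la$,}
\end{equation}
where $\theta$ lies outside the band and $m$ is monomial of class $p+1$.

\smallskip\noindent
\emph{Case} (Q). By Theorem \ref{thm:terms}, we can assume that $f$ is a term, and argue by induction on its length. Variables and constants are normal, as are products, reciprocals and roots of normal functions. A sum of two normal functions is monomial times tame. Suppose that $f=G(f_1,\dots,f_k)$, with $G$ a restricted $\cQ$-function and the $f_i$ normal. On suitable bands, either $f=0$, or $(f_1,\dots,f_k)$ stays in the cube of $G$. In the latter case the $f_i$ are tame, and so is $f$. In both remaining cases, \eqref{eq:prep} and Lemma \ref{lem:mon}(4) make $f$ normal on smaller bands.

\smallskip\noindent
\emph{Case} (P). Put $q=p+1$. Choose bands on which \eqref{eq:prep} holds, $f$ is $\cC^{q+1}$, and each $\p_s^kf$, $k\le q+1$, has constant sign (possibly zero). Suppose $f\ne0$. On $[s-\Delta/2,s+\Delta/2]$ we have $|f|\lesssim m(x,s)$. For $1\le k\le q$, the function $|\p_s^kf|$ is monotone, so it is at least its value at $s$ on one half of this interval. The $k$th finite difference with step $\Delta/(2k)$ on that half gives $\Delta^k|\p_s^kf|\lesssim m$.

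The function $\varrho$ of (B3) is a polynomial of degree $\le2$ in $s$, with $|\p_s\varrho|\le1$ and $|\p_s^2\varrho|\le1/\Delta$. Hence $|(\ts\p_\ts)^kf|\lesssim m$ for $k\le q$. By Lemmas \ref{lem:mon}(3) and \ref{lem:reg}, $|f|/m$ is tame after refining the base. It is a unit because $|f|/m\asymp1$.
\end{proof}

Lemma \ref{lem:bands} and (B1) give Proposition \ref{prop:fun} for $\IT^{n+1}$, which completes the induction.

\section{Straightening a definable mapping}\label{sec:straight}

In this section, we dissect the source and target so that a mapping becomes a projection on each cell. We first find conditions under which a function of one variable can be straightened by cutting only at prescribed levels.

\subsection{Cutting at prescribed levels}
In this subsection, $f(x,s)$ is a bounded definable $\cC^1$ function on $\IT^n\times\IT$, and $\om:=s\p_sf>0$. We write $f(x,0)$ and $f(x,\infty)$ for its limits at the ends of a fibre.

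\begin{lemma}[Integration of a monomial function]\label{lem:int}
Suppose that $f$ and $\om$ are monomial of class $p+1$. After refining the base, $f-f(x,0)$ and $f(x,\infty)-f$ are monomial of class $p$.
\end{lemma}

\begin{proof}
We treat $F=f-f(x,0)$; the other end is symmetric. On each cube of a suitable toric model, $\om$ is comparable to a product of powers of the coordinates. So, after refining the base, there are $0=\theta_0<\dots<\theta_l=\infty$ such that $\om\asymp a_j(x)s^{\la_j}$ between $\theta_j$ and $\theta_{j+1}$. For $s<s'$ in this band, we claim that
\begin{equation}\label{eq:int}
f(x,s')-f(x,s)\lesssim\om(x,s)+\om(x,s').
\end{equation}
If $\la_j\ne0$, this follows by integration. If $\la_j=0$, then
\[
(f(x,s')-f(x,s))/a_j(x)\asymp\log(s'/s).
\]
No definable function is comparable to $\log$ at $\infty$. By definable choice, $s'/s$ is therefore bounded, uniformly in $x$, and \eqref{eq:int} follows again.

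Since $f$ is bounded, $\la_0>0$. So $F(x,s)\lesssim\om(x,s)+\sum_{0<\theta_j\le s}\om(x,\theta_j)$. Conversely, integration over $[s'/2,s']$ gives $F(x,s)\gtrsim\om(x,s')$ for all $s'\le s$. Hence
\[
F\asymp m:=\om(x,s)+\sum_{j=1}^{l-1}\om\Bigl(x,\frac{s\theta_j}{s+\theta_j}\Bigr).
\]
After refining the base, $m$ is monomial and $f(x,0)$ is normal, of class $p+1$. In case (Q), Lemma \ref{lem:mon}(2) and (4) show that $F$ is monomial. In case (P), $|(s\p_s)^kF|\lesssim\om\le m$ for $1\le k\le p+1$. So Lemma \ref{lem:reg} applies to $F/m\asymp1$.
\end{proof}

\begin{lemma}[Gradient inequality]\label{lem:grad}
After refining the base, there are finitely many definable functions $c_i(x)$ such that
\begin{equation}\label{eq:grad}
\min_i|f-c_i|\lesssim\om.
\end{equation}
\end{lemma}

\begin{proof}
Let $s=h(x,c)$ be the inverse of $c=f(x,s)$. By Lemma \ref{lem:bands}, the domain of $h$ decomposes into bands, with ends $c_i$, on which $h$ is monomial. By Lemma \ref{lem:mon}(3) and (B3), $\min_i|c-c_i|\cdot\p_c\log h\lesssim1$. But $\p_c\log h=1/\om$.
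\end{proof}

\begin{lemma}[Straightening at given levels]\label{lem:levels}
Suppose that $f$ and $\om$ are monomial of class $p+1$. Let $c_i(x)$ be finitely many definable functions which satisfy \eqref{eq:grad} and include $f(x,0)$ and $f(x,\infty)$. After refining the base, there is a vertical dissection of class $p$ such that, in the coordinates $(x,s)$ of each cell, $f=[c_i,c_j](s)$ for some $c_i<c_j$.
\end{lemma}

\begin{proof}
We can assume that the $c_i$ are totally ordered. Their level sets decompose $\IT^n\times\IT$ into bands $\{c<f<c'\}$, where $c<c'$ are consecutive levels. On such a band, $f$ and $\tilde\om:=\ts\p_\ts f=(\varrho/s)\om$ are monomial of class $p+1$. By Lemma \ref{lem:int}, we can assume that $F=f-c$ and $F'=c'-f$ are monomial of class $p$.

We claim that $\min(F,F')\lesssim\tilde\om$. If $\Delta\ge s/2$, this follows from \eqref{eq:grad}. If $\Delta<s/2$, integration from $s$ to the nearest end gives $\min(F,F')\lesssim(\Delta/s)\om\lesssim\tilde\om$. Therefore
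\[
\ts\p_\ts\log(F/F')=\tilde\om/F+\tilde\om/F'\gtrsim1.
\]
So $(x,F/F')$ is a vertical frame of the band, and $f=[c,c'](F/F')$.
\end{proof}

\subsection{One component in several variables}

\begin{proposition}\label{prop:one}
Let $f:\IT^n\times\IT^d\to(0,1)$ be definable, with $d\ge1$. There is a dissection over $\IT^n$, in the coordinates $(x,y)$ of each cell of which
\[
f=\al(x)\qquad\text{or}\qquad f=[\al(x),\be(x)](y_1),
\]
where $\al,\be$ are definable and, in the second case, $0\le\al<\be\le1$.
\end{proposition}

\begin{proof}
We argue by induction on $d$, for all $n$ and $p$.

\smallskip\noindent
\emph{The case $d=1$.} By Lemma \ref{lem:bands}, we can assume that $f$ and $y\p_yf$ are normal of class $p+1$. If $y\p_yf=0$, we are done. Otherwise we can assume that it is positive, after replacing $y$ by $1/y$. Now apply Lemmas \ref{lem:grad} and \ref{lem:levels}.

\smallskip\noindent
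\emph{The case $d=2$.} Write $(y,s)$ for the fibre coordinates. Apply the case $d=1$ with base $(x,y)$. Since this base can be refined cylindrically, we get a dissection over $\IT^n$. On a cell where $f$ does not depend on $s$, we apply the case $d=1$ again. So we can assume that
\[
f=[\al(x,y),\be(x,y)](s),\qquad0\le\al<\be\le1.
\]
By Lemma \ref{lem:bands} in the variable $y$, we can also assume that $\al$, $\be$, $\be-\al$, $\al':=y\p_y\al$ and $\be':=y\p_y\be$ are normal of class $p+1$.

Suppose that $\al'\be'<0$. Then $c(x)=\sup_y\al$ satisfies $\al<c<\be$. Split the cell into the bands $f<c$ and $f>c$, refining the base $(x,y)$ cylindrically, and apply Lemma \ref{lem:bands} in $y$ again. On each new cell one of the two ends is $c(x)$. So, after replacing $y$ by $1/y$ if necessary, we can always assume that $\al',\be'\ge0$.

By Lemma \ref{lem:grad}, there are finitely many definable functions $c_i$ \emph{of $x$ alone} such that
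\[
\min_i|\al-c_i|\lesssim\al',\qquad\min_i|\be-c_i|\lesssim\be'.
\]
(If $\al'=0$, we include $\al$ among the $c_i$, and likewise for $\be$.) We also include $\al(x,0)$ and $\be(x,\infty)$.

Now pass to the vertical frame $(x,z,s)$, where $z=y/s$, and regard $(x,z)$ as the base. In the old coordinates, the new vector field $s\p_s$ is $y\p_y+s\p_s$. Applying it to $f=\al+(\be-\al)s/(1+s)$, we get
\[
\om=\frac{\al'+\be's}{1+s}+\frac{(\be-\al)s}{(1+s)^2}.
\]
By Lemma \ref{lem:mon}(2), $f$ and $\om$ are monomial of class $p+1$. If $s\le1$, then
\[
\min_i|f-c_i|\le(f-\al)+\min_i|\al-c_i|\lesssim(\be-\al)s+\al'\lesssim\om.
\]
If $s\ge1$, the same estimate follows using $\be$. Along a line $z=\text{const}$, the limits of $f$ are $\al(x,0)$ and $\be(x,\infty)$.

Lemma \ref{lem:levels} therefore applies over the base $(x,z)$, which we refine cylindrically. The result is a dissection over $\IT^n$ on whose cells $f=[c_i,c_j](s)$, and the $c_i$ still depend only on the first $n$ coordinates. Finally, exchange the two fibre coordinates.

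\smallskip\noindent
\emph{The case $d\ge3$.} Apply the case $d=2$ with base $\IT^{n+d-2}$, refined cylindrically. On each cell, $f$ is then independent of the last coordinate, and we conclude by induction.
\end{proof}

\subsection{All components}
For $k\le\min(m,n)$, define $\pi_k:\IT^m\to\IT^n$ by $\pi_k(t)=(t_1,\dots,t_k,1,\dots,1)$.

\begin{theorem}[Straightening of mappings]\label{thm:straight}
Consider finitely many monomial mappings $f:\IT^m\to\IT^n$, all of constant rank $k$. There are a dissection of their common target and dissections of their sources such that each source cell is mapped into a target cell, and the mapping is $\pi_k$ in the coordinates of these cells.
\end{theorem}

\begin{proof}
The set of pairs $(t,A)\in\IT^m\times\mathrm{GL}_n(\IR)$ such that the first $k$ rows of $A\cdot d\log f(t)$ are dependent is definable. Its fibre over each $t$ is nowhere dense. So its fibre over $A$ is nowhere dense for all $A$ outside a nowhere dense set. Choose such an $A$ with rational entries, for all $f$ at once, and apply the frame $\log t\mapsto A\log t$ to the target. Then $(f_1,\dots,f_k)$ has rank $k$ on a dense set.

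We show by induction on $j\le k$ that there are dissections of $\IT^j$ and of the sources such that $(f_1,\dots,f_j)$ maps each source cell $\IT^j\times\IT^{m-j}$ onto a cell of $\IT^j$ by the projection. This property is preserved if a cell of $\IT^j$ is refined together with all source cells over it.

Let $j<k$ and fix a cell of $\IT^j$. Apply Proposition \ref{prop:one} to $f_{j+1}/(1+f_{j+1})$ on all source cells over it, with a common refinement of the base. The first alternative is excluded by the rank condition. So, on each source cell, $y_1$ is the pull-back of the standard coordinate of a band $\al<t_{j+1}/(1+t_{j+1})<\be$ of the target. After refining the base, all these $\al$ and $\be$ are totally ordered. Decompose the target into the bands between them, and each source cell into the inverse images of these bands. By (B1), this gives the assertion for $j+1$.

Once $j=k$, the remaining components of $f$ depend only on the base point $x$, since $f$ is $\cC^1$ of rank $k$ and the fibres are connected. Over a fixed cell of $\IT^k$, the images of the source cells are thus finitely many graphs of definable mappings to $\IT^{n-k}$. After refining the base, their $t_l$-components are totally ordered, for each $l>k$. Decompose the factor $t_l$ into bands at the midpoints between consecutive distinct components. Each graph lies in a product of bands, and each product contains at most one graph, say $\ts_l=\ga_l(x)$, $l>k$. Refine the base so that the $\ga_l$ are monomial, and replace $\ts_l$ by $\ts_l/\ga_l$.
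\end{proof}

\section{Semistable reduction of a toric projection}\label{sec:toric}

It remains to make $\pi_k$ semistable on given toric models. We use the following result.

\begin{theorem}[Adiprasito--Pak {\cite[Thm.\,1.1]{AP}}]\label{thm:AP}
Two triangulations of a compact polyhedron in $\IR^k$, with vertices in $\IK^k$, have a common iterated stellar subdivision with vertices in $\IK^k$.
\end{theorem}

It follows that \emph{finitely many toric models of $\IT^k$ have a common combinatorial modification}. Indeed, given two fans, subdivide the first until it refines the second. Intersect both with the polyhedral sphere formed by the convex hulls of the generators of the cones of the second, and apply the theorem. Power substitutions then make the generators agree. The general case follows by induction.

\begin{lemma}[Projection along one coordinate]\label{lem:slab}
Let $X_\Si$ be a toric model of $\IT^m$, and let $\pi:\IT^m\to\IT^{m-1}$ forget $t_m$. There is a modification of $X_\Si$, on each component of which $\pi$ extends to a dominant semistable mapping to some toric model of $\IT^{m-1}$.
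\end{lemma}

\begin{proof}
We also write $\pi$ for the linear projection with kernel $\IR e_m$.

\smallskip\noindent
\emph{Step 1: slabs.}
We can assume that $\Si$ is the inner normal fan of a polytope $P$ with vertices in $\IK^m$. To see this, let $\ell_i$ be equations of the walls of $\Si$, and subdivide so that no $\ell_i$ changes sign on a cone. As always after star subdivisions, there is a function $\psi$ which is linear on the new cones and strictly convex across the new walls inside each old maximal cone. For large $C$, the function $\psi+C\sum|\ell_i|$ is strictly convex across all walls.

Call the last coordinate $\nu_m$ of $\nu\in P$ its \emph{height}, and let $P_\ka$ be the face of $P$ on which the elements of $\ka\in\Si$ are minimal. Put
\[
\mu=\sum_\nu\nu_mt^\nu\Big/\sum_\nu t^\nu,\qquad\xi=t_m\p_{t_m},
\]
where $\nu$ runs over the vertices of $P$. After power substitutions, $\mu$ is regular on $X_\Si$. On $O_\ka$, it is a mean of the heights of the vertices of $P_\ka$, with positive weights, and $\xi\mu$ is their variance.

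Call a cone \emph{critical} if its span contains $e_m$. If $\ka$ is critical, then $P_\ka$ has constant height and the flow of $\xi$ fixes $O_\ka$. Otherwise $\xi\mu>0$ on $O_\ka$. Every trajectory stays in one stratum and converges to a fixed point at each end.

Cut $X_\Si$ at one level of $\mu$ between each two consecutive heights of vertices. We treat each resulting slab $S$ separately. Let $c$ be the one height of a vertex that lies in $\mu(S)$. Replacing $t_m$ by $1/t_m$ if necessary, we can assume that $c$ is not the smallest height. Then $S$ has a bottom $\{\mu=a\}$, with $a<c$.

\smallskip\noindent
\emph{Step 2: subdivision.}
A critical cone has a unique minimal critical face $\ga$. Write $e_m=w_+-w_-$, with $w_\pm$ in the relative interiors of complementary faces $\ga_\pm$ of $\ga$. On $P_{\ga_+}$, the height is maximal exactly on $P_\ga$. On $P_{\ga_-}$, it is minimal exactly on $P_\ga$.

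Suppose that $P_\ga$ has height $c$. Then $w_-\ne0$, since $c$ is not the smallest height. Moreover, a critical cone of height $c$ which contains $\ga_+$ or $\ga_-$ must contain $\ga$.

Let $\Si'$ be obtained by star subdivision at the nonzero vectors $w_\pm$, for all $\ga$ of height $c$. Let $S'\subset X_{\Si'}$ be the inverse image of $S$; it is a combinatorial modification of $S$. Each critical cone of height $c$ is subdivided only at its own $w_\pm$, and each maximal cone of its subdivision has the nonzero $w_\pm$ as rays. A critical cone $\ka\in\Si'$ whose stratum meets $S'$ is a face of such a maximal cone. Since $e_m=w_+-w_-$ lies in its span, $\ka$ also has the nonzero $w_\pm$ as rays.

\smallskip\noindent
\emph{Step 3: the base.}
The bottom $Z=\{\mu=a\}$ of $S'$ is transverse to $\xi$, so $(t_1,\dots,t_{m-1})$ is a frame of $Z$. By Lemma \ref{lem:frame}, each component of $Z$ meets every trajectory in $\IT^m$. Since $\mu$ increases along trajectories, $Z$ is connected. So $Z=X_T$, where $T$ consists of the cones $\pi(\ka)$ with $\ka\in\Si'$ and $O_\ka\cap Z\ne\emptyset$.

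We claim that $\pi(\ka)\in T$ whenever $O_\ka$ meets $S'$. First let $\ka$ be critical, and let $\ka'$ be its facet omitting $w_-$. Then $\pi(\ka')=\pi(\ka)$, because $\pi(w_-)=\pi(w_+)$. The smallest cone of $\Si$ containing $\ka'$ contains $\ga_+$ but not $\ga_-$. Hence $\mu<c$ on $O_{\ka'}$. At points of $O_{\ka'}$ near $O_\ka$ we have $\mu>a$. The backward trajectory from such a point tends to a fixed point of height $<c$, so it crosses $Z$. Thus $\pi(\ka)\in T$.

If $\ka$ is not critical, a backward trajectory from $O_\ka\cap S'$ either meets $Z$ or tends to a fixed point in $S'$. In the latter case, $\ka$ is a face of a critical cone just considered, and $\pi(\ka)$ is a face of its image. This proves the claim.

In particular, the generator $b$ of a face meeting $S'$ projects to $0$ or into a ray of $T$. Choose new generators of $T$ which equal $\la_b\pi(b)$, with $\la_b\in\La$, for all $b$ over the given ray. Make the power substitutions of exponents $\la_b$ on $S'$. Generators now project to generators or to $0$. So $\pi$ extends to a regular mapping $S'\to X_T$ satisfying the first condition of Lemma \ref{lem:crit}. Its log differential is surjective. This is clear away from the top and bottom of $S'$, and there it holds because $\xi\mu\ne0$.
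\end{proof}

\begin{proposition}\label{prop:toric}
Let $X_1,\dots,X_N$ be toric models of $\IT^m$, and $Y$ a toric model of $\IT^n$. There are modifications $X_i'\to X_i$ and a combinatorial modification $Y'\to Y$ such that:
\begin{enumerate}
\item the functions $z_l=(t_l-1)/(t_l+1)$, $l>k$, are regular on $Y'$, and are among the non-boundary coordinates of a chart near each point of their common zero set $Z'$;
\item $\pi_k$ extends to dominant semistable mappings $X_i'\to Z'$.
\end{enumerate}
In particular, each $X_i'\to Y'$ is transverse semistable.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ext}, we can assume that the $z_l$ are regular on $Y$. Then the last $n-k$ coordinates of $\IR^n$ change sign on no cone. So the cones in $\IR^k\times0$ form a fan, whose toric model $Z$ is the common zero set of the $z_l$. Property (1) holds because the $d\log t_l$ are independent, and it persists under combinatorial modification.

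Each $X_i$ has a modification whose components map, by dominant semistable extensions of the projection, to toric models of $\IT^k$. This follows by induction on $m-k$: apply Lemma \ref{lem:slab}, apply the inductive hypothesis to each toric model of $\IT^{m-1}$ that occurs, and lift by Lemma \ref{lem:lift}.

By Theorem \ref{thm:AP}, $Z$ and these finitely many toric models of $\IT^k$ have a common combinatorial modification $Z'$. The operations giving $Z'\to Z$, performed on the fan of $Y$, give $Y'$. Now apply Lemma \ref{lem:lift} to each component of the sources.
\end{proof}

\section{Proof of global monomialization}\label{sec:proof}

\subsection{Definable mappings}
Call a finite disjoint union of toric models of the same dimension a \emph{toric union}.

\begin{theorem}\label{thm:union}
Let $X,Y$ be toric unions, and let $f$ be a definable mapping from a dense open subset of $X^\circ$ to $Y^\circ$. There are modifications $X'\to X$ and $Y'\to Y$, and a semistable mapping $f':X'\to Y'$ which lifts $f$ on a dense open set. If $f$ has constant rank on a dense open set, we can take $f'$ transverse and $Y'$ a toric union.
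\end{theorem}

\begin{proof}
By Proposition \ref{prop:fun} and Lemma \ref{lem:real}, we can assume that, on the interior of each component of $X$, $f$ is a monomial mapping of constant rank into one component of $Y^\circ$.

Suppose first that the rank is $k$ everywhere. Over each component of $Y$, apply Theorem \ref{thm:straight}, and realize the dissections by Lemma \ref{lem:real}. Then apply Proposition \ref{prop:toric} over each target cell. This proves the theorem in this case. We record two consequences.

\smallskip
(a) Cut each component of $Y'$ that meets the image by the functions $z_l$. The result is still a toric union, as in the proof of Lemma \ref{lem:real}. On the side where all $z_l\ge0$, the set $Z'$ is a corner. So we can arrange instead that each component of $X'$ has a dominant semistable mapping to a corner of $Y'$.

\smallskip
(b) A dominant semistable mapping in equal dimensions is a local isomorphism, by \eqref{eq:ss}. If the models are compact and the mapping is bijective between dense open sets, it is an isomorphism. So two toric unions which are modifications of $Y$ have a common modification which is a toric union.

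\smallskip
In general, let $X_k$ be the union of the components on which the rank is $k$. Apply (a) to each $X_k$, obtaining modifications $Y_k\to Y$. By (b), the $Y_k$ have a common modification $Y'$. Lemma \ref{lem:lift} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def} and Corollary \ref{cor:fact}]
The cube $[0,1]^n$ is a toric model, with frame $u_i/(1-u_i)$. So Theorem \ref{thm:def} is a case of Theorem \ref{thm:union}. Both parts of the corollary follow from the corresponding theorems as in (b).
\end{proof}

\subsection{Cutting a manifold into toric models}
From now on we are in case (Q).

\begin{lemma}\label{lem:cut}
Let $X\subset\IR^n$ be a compact $n$-dimensional $\cQ$-submanifold with corners. Suppose that each face is a connected component of the zero set of a nonnegative regular function on $X$, which has order $1$ along it. Then finitely many successive cuts by polynomials turn $X$ into a toric union. Each polynomial can be changed by any sufficiently small constant before the next is chosen.
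\end{lemma}

\begin{proof}
We first show, by induction on $n$, that every compact $\cC^\infty$ model can be divided by successive $\cC^\infty$ cuts into pieces that have a $\cC^\infty$ frame with integer orders. This is trivial for $n=0$. If it holds for $F$, it holds for $F\times[0,1]$.

A compact simple polytope $\{\rho_j\ge0\}\subset\IR^n$, where the $\rho_j$ are affine with integer gradients $a_j$, has the frame $\log t=\sum a_j\log\rho_j$ (cf.\ \cite{Gu}). Indeed, the Cauchy--Binet formula gives
\[
d\log t_1\wedge\dots\wedge d\log t_n
=\sum_{|J|=n}\frac{\det(a_j)_{j\in J}^2}{\prod_{j\in J}\rho_j}\,dx_1\wedge\dots\wedge dx_n,
\]
which is a nowhere vanishing log volume form.

Take a generic smooth function $h$ on the model. Its restrictions to the strata have finitely many critical points, with distinct values. By the Morse lemma, near such a point $a$ there are coordinates with $h-h(a)=\sum\pm u_i+\sum\pm v_j^2$. Put $\rho=\sum u_i+\sum v_j^2$, and take $0<\de<\ep$ small. Cut along $h=h(a)\pm\de$ for every $a$. The slabs without critical points are products $F\times[0,1]$, by Ehresmann's theorem.

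On the strata of $\{\rho=\ep\}$ defined by the vanishing of some $u_i$ and $v_j$, the function $h$ is critical only where $h-h(a)=\pm\ep$. So the slab containing $a$ can be cut along $\rho=\ep$, and its outer part is again a product. Its inner part can be cut along all $v_j=0$. Each piece is then obtained from the simple polytope
\[
\Bigl\{\zeta\ge0,\ \ \sum\zeta_i\le\ep,\ \ \Bigl|\sum\pm\zeta_i\Bigr|\le\de\Bigr\}
\]
by the power substitutions $\zeta=(u,v^2)$, and so has a frame. This completes the induction.

Now return to $X$. Replace the first cutting function by a $\cC^1$-close polynomial. All functions on the segment joining the two define cuts, so the pieces change only by a diffeomorphism, by Ehresmann's theorem. By induction on the number of cuts, we can use polynomials throughout, with the stated freedom. The pieces still satisfy the hypothesis on faces.

Let $H$ be a face of a piece, and $\rho$ a function given by that hypothesis. Choose a polynomial $R$ which is positive on $H$ and negative on the rest of $\{\rho=0\}$. Then $\rho_H=\sqrt{R^2+\rho}-R$ is regular, has order $1$ along $H$, and is positive elsewhere (a device of Mostowski). A $\cC^\infty$ frame can be written $t_i=U_i\prod_H\rho_H^{a_{iH}}$, with $U_i$ smooth and positive. Replacing the $U_i$ by $\cC^1$-close polynomials, we get a frame of class $\cQ$. Now apply Lemma \ref{lem:frame}.
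\end{proof}

\subsection{Removing the corners}
A \emph{colouring} of a model assigns to each component $X$ a finite $\IF_2$-vector space $V$, and to each face $H$ of $X$ a vector $\chi(H)\in V$. Faces through a common point must have linearly independent colours. Put
\[
\widehat X=(X\times V)/\!\sim,\qquad(a,g)\sim(a,g+\chi(H))\ \text{ for }a\in H,
\]
and take the disjoint union over the components.

Let $(u,v)$ be a chart centred at $a$, with faces $H_i=\{u_i=0\}$. Near $(a,g)$, define $\hat u_i=(-1)^{\epsilon_i}\sqrt{u_i}$ on the copy of $X$ indexed by $g+\sum\epsilon_i\chi(H_i)$. The transition mappings between the charts $(\hat u,v)$ have the form
\[
\hat u_i'=\pm\hat u_i\,U_i(\hat u^2,v)^{1/2},\qquad v'=W(\hat u^2,v),
\]
with units $U_i$ and $W$ regular. So $\widehat X$ is a $\cQ$-manifold without boundary. The inverse images $\widehat H$ of the faces form an SNC divisor.

\begin{lemma}[Reflection of a modification]\label{lem:double}
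Let $X'\to X$ be one of the operations of Definition \ref{def:mod}, with $X$ coloured. Then $X'$ can be coloured so that $X'\to X$ is covered by a compatible global blowing-up or power substitution $\widehat{X'}\to\widehat X$.
\end{lemma}

\begin{proof}
Faces not mentioned below keep their colours.

For a cut by $g$, replace $V$ by $V\oplus\IF_2$, and colour the new faces by the new basis vector. Then $\widehat{X'}$ is obtained by cutting $\widehat X$ along $\{g=0\}$ and doubling, with $g=\pm\hat u^2$. This is the power substitution of exponent $2$.

For the blowing-up of a component of $H_1\cap\dots\cap H_c$, colour the new face by $\sum\chi(H_i)$. Changing the sign of its coordinate then changes the signs of all of $\hat u_1,\dots,\hat u_c$. So the charts are $\hat u_j=\hat u_j'$, $\hat u_i=\hat u_j'\hat u_i'$, and $\widehat{X'}$ is the ordinary blowing-up of the inverse image of the centre.

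For a power substitution of odd exponent $k$ along $H$, keep the colouring; then $\hat u=(\hat u')^k$. If $k$ is even, replace $V$ by $V\oplus\IF_2$, and recolour $H$ by the new basis vector. This cuts $\widehat X$ along $\widehat H$ and doubles it, with $\hat u=\pm(\hat u')^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a locally finite covering of $M$ by coordinate balls $B_1,B_2,\dots$, relatively compact in charts adapted to $D$. Take them so small that $\overline B_i$ lies in the chart of $B_j$ whenever it meets $\overline B_j$. By Sard's theorem, we can choose the radii so that the spheres $\p B_i$ and $D$ together have simple normal crossings.

Cut $M$ along $\p B_1$, then cut the part outside $B_1$ along $\p B_2$, and so on. Cut each compact piece so obtained along the components of $D$, and apply Lemma \ref{lem:cut}. This divides $M$ into a locally finite family of toric models $X_i$.

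Divide $N$ into toric models $Y_j$ in the same way. Among disjoint closed subsets of $N$, only countably many can have an inverse image with interior points. So we can choose the radii and the constants in Lemma \ref{lem:cut} so that $\Phi^{-1}(\bigcup Y_j^\circ)$ is dense in $M$.

Each $\Phi(X_i)$ meets only finitely many $Y_j$, and $\Phi$ is definable in toric coordinates, by compactness. By Proposition \ref{prop:fun} and Lemma \ref{lem:real}, we can therefore assume that each $X_i^\circ$ is mapped into a single $Y_j^\circ$. Since $\Phi$ is proper, only finitely many $X_i$ are mapped into a given $Y_j$. Apply Theorem \ref{thm:union} to their union, for each $j$.

We obtain locally finite sequences of operations $X\to M$ and $Y\to N$, and a semistable mapping $f:X\to Y$. It lifts $\Phi$ everywhere, by continuity, and it is transverse if the generic rank of $\Phi$ is constant. Finally, make a power substitution of exponent $2$ along every face of $X$ and of $Y$. This preserves the form \eqref{eq:ss}.

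Start from the trivial colourings of $M$ and $N$, and apply Lemma \ref{lem:double} at each step. We get $\s:\widehat X\to M$ and $\tau:\widehat Y\to N$ as in (1). The final divisors are the inverse images of the boundaries. Because of the last substitutions, the colours of all faces of any one component of $X$ are linearly independent.

Consider a component $X_0$ of $X$, mapped into a component $Y_0$ of $Y$, with vector spaces $V$ and $V'$. By \eqref{eq:ss}, each face $H$ of $X_0$ is mapped into at most one face $G$ of $Y_0$ that does not contain $f(X_0)$. Choose a linear mapping $L:V\to V'$ with $L(\chi(H))=\chi(G)$ if there is such a face $G$, and $L(\chi(H))=0$ otherwise. Then
\[
\tPhi(a,g)=(f(a),L(g))
\]
is a well-defined mapping $\widehat X\to\widehat Y$, and $\tau\circ\tPhi=\Phi\circ\s$. In the reflected charts, $\tPhi$ is given by $\hat x_j=\prod_{i\in I_j}\hat u_i$, since both sides have the same square and the same sign. The other components are still $y_l=v_l$ and $0$. So $\tPhi$ is a semistable $\cQ$-morphism, and it is transverse whenever $f$ is.
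\end{proof}

\end{document}
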